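\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\cA}{\mathcal A}\newcommand{\cC}{\mathcal C}\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}\newcommand{\cM}{\mathcal M}\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}\newcommand{\cW}{\mathcal W}
\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}
\DeclareMathOperator{\Rep}{Rep}\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Ad}{Ad}
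\DeclareMathOperator{\ch}{ch}\newcommand{\id}{\mathrm{id}}
\newcommand{\sub}[1]{\medskip\noindent{\it #1}\ }

\begin{document}

\title{Ergodic actions of compact Lie groups and classification of tensor $C^*$--categories}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the ergodic actions of a compact Lie group $G$ on operator algebras, and the tensor $C^*$--categories generated by an image of $\Rep(G)$. Every ergodic action is obtained from a matrix algebra by induction and by a deformation along a torus. In particular, no compact semisimple Lie group acts ergodically on a $II_1$ factor. This answers a question of H\o egh-Krohn, Landstad and St\o rmer, settled for $SU(2)$ by Wassermann.

Every tensor $C^*$--category with irreducible unit generated by an image of $\Rep(G)$ turns out to be the category of equivariant modules over a twisted group algebra of a finite normal subgroup of a closed subgroup of $G$. Thus, for compact Lie groups, the coefficient algebra in the bimodule theorem of Pinzari and Roberts can be taken finite dimensional, with no type $I$ assumption. An example shows that it cannot always be reduced to the scalars, so that their embedding theorem needs correction. We also obtain all the unitary fibre functors on $\Rep(G)$.
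\end{abstract}

\tableofcontents

\section{Introduction}

Restriction to a closed subgroup $K$ of a compact group $G$ is a tensor functor $\Rep(G)\to\Rep(K)$ whose image generates the target. Conversely, let $\cM$ be a tensor $C^*$--category with irreducible unit, generated by the image of a tensor functor $\mu:\Rep(G)\to\cM$. If the permutation symmetry of $\Rep(G)$ extends to $\cM$, Doplicher--Roberts duality shows that $\mu$ is a restriction functor. Without a symmetry, the possible pairs $(\cM,\mu)$ were not known, even for $\cM$ the category of Hilbert spaces.

Pinzari and Roberts \cite{PR} attach to $\mu$ an ergodic action of $G$ on a $C^*$--algebra $\cC$. Their main theorem realizes $\cM$ as a full subcategory of the equivariant Hilbert $\cC$--bimodules. Neshveyev and Yamashita \cite{NY} later showed that the algebras which occur are exactly the ergodic braided-commutative Yetter--Drinfeld algebras. Both results hold for compact quantum groups, and both describe $\cM$ through an algebra which is usually infinite dimensional and no better known than $\cM$. To go further, Pinzari and Roberts assume that $G$ is a Lie group and that $\cC''$ is of type $I$. They point out that this assumption is tied to a problem raised in \cite{HLS}: can a compact simple Lie group act ergodically on the hyperfinite $II_1$ factor?

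Ergodic actions of compact abelian groups are classified in \cite{OPT}. Wassermann \cite{W3} classified those of $SU(2)$, and found that they are all of type $I$. Actions of full multiplicity correspond to unitary fibre functors, or dual $2$--cocycles \cite{La,W2}; see \cite{W4,NT} for results on these, and \cite{Mo} for finite groups. For the $q$--deformations with $q\neq1$ the dimension preserving fibre functors are known, but $q=1$ is left open in \cite{NY2}. In the algebraic setting, Etingof and Gelaki asked whether a reductive group with a minimal $2$--cocycle has a torus as identity component; Gelaki \cite{Ge} has recently proved this for cocycles which deform to the trivial one. To our knowledge the problem of \cite{HLS} has remained open even for $SU(3)$.

This paper solves these classification problems for all compact Lie groups, in the unitary setting. We show that an ergodic action of a connected group on a factor is the tensor product of a matrix algebra and a noncommutative torus, Theorem \ref{connected}. A general ergodic action is induced from a deformation, along a torus, of a homogeneous bundle of matrix algebras, Theorem \ref{ergodic}. This gives the exact list of compact Lie groups which act ergodically on the hyperfinite $II_1$ factor, Corollary \ref{hyperfinite}. None of them is semisimple.

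We then show that every $\cM$ as above is the category of $K$--equivariant modules over a twisted group algebra $\cD$ of a finite normal subgroup of a closed subgroup $K\subset G$, and we determine $\mu$, Theorem \ref{tensor}. For finite $G$ this is due to Davydov \cite{Da1}. The case $\cD=\C$ gives $\cM\simeq\Rep(K)$, which is the conclusion stated in \cite[Theorem 6.7]{PR} under the type $I$ assumption. That conclusion is too strong: Example \ref{semion} has $G=SU(2)$ and $\cC$ commutative, and does not embed into the Hilbert spaces. As a special case of Theorem \ref{tensor} we find all the unitary fibre functors, Corollary \ref{fibre}.

The proof of Theorem \ref{connected} has two steps. If the Lie algebra acts by outer derivations, an estimate on the ground state of a perturbed Casimir operator shows that there are only finitely many irreducible equivariant modules. This step was suggested by the theory of crystallographic groups and of harmonic cocycles. The finitely many modules are then assembled into an algebra which is the analogue of the full centre \cite{Da2}. Its character has a symmetry, familiar for fusion categories as modular invariance. Combined with Cohen's idempotent theorem \cite{Co}, this symmetry is incompatible with Weyl's integration formula unless the group is abelian.

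Sect.\ 2 fixes notation and Sect.\ 3 states the results. The finiteness theorem for modules is proved in Sect.\ 4. Sect.\ 5 contains a lemma in commutative harmonic analysis, which is applied in Sect.\ 6. Ergodic actions are classified in Sect.\ 7 and tensor functors in Sect.\ 8. Two computations with traces are left to an appendix.

\section{Notation and preliminaries}

\sub{2.1. Groups and categories.}
Throughout, $G$ is a compact Lie group, not necessarily connected, with identity $e$ and identity component $G^0$. We write $S_G$ for the commutator subgroup of $G^0$ and $Z_G$ for the identity component of the centre of $G^0$, so that $G^0=S_GZ_G$. Character groups are written additively. $\Rep(G)$ is the category of finite dimensional unitary representations. The coefficients of $V$ in an orthonormal basis $(\varepsilon_a)$ are denoted by $V_{ab}$, and its character by $\ch_V$. The coefficients span the algebra $\cO(G)$.

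Tensor $C^*$--categories have subobjects, direct sums and an irreducible unit $\iota$, and arrow spaces are denoted by $(X,Y)$. Tensor functors are unitary but need not be strict; they are the relaxed tensor functors of \cite{PR}. We call $\mu:\Rep(G)\to\cM$ {\it dominant} if every object is a subobject of some $\mu V$.

\sub{2.2. Ergodic algebras.}
An {\it ergodic $G$--algebra} is the $^*$--algebra $\cA$ of $G$--finite elements of a von Neumann algebra $A$ with a continuous ergodic action $\alpha$ of $G$. An ergodic $C^*$--action has the same $G$--finite elements as its weak closure, so nothing is lost. By \cite{HLS}, the invariant state $\tau$ is a faithful trace, and each irreducible representation has finite multiplicity in $\cA$. The isotypic components for $G^0$ are then finite dimensional too. We call $\cA$ {\it factorial} if its centre is $\C$, or equivalently if $A$ is a factor.

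For a closed subgroup $L$ and an ergodic $L$--algebra $\cA_1$, $\Ind_L^G\cA_1$ consists of the $G$--finite functions $f:G\to\cA_1$ with $f(gl)=\alpha_l^{-1}f(g)$. We use Takesaki's imprimitivity theorem \cite{Ta,W1} in the following form. An invariant unital $^*$--subalgebra of the centre of $\cA$ is isomorphic to $\cO(G/L)$ for some $L$, and then $\cA\simeq\Ind_L^G\cA_1$, where $\cA_1$ is the fibre of $\cA$ at the base point. If the subalgebra is the whole centre, $\cA_1$ is factorial.

\sub{2.3. Twisting.}
A {\it twisting form} of $G$ is a $G$--invariant alternating biadditive map $r:\widehat{Z_G}\times\widehat{Z_G}\to\R$. Given an ergodic $G$--algebra $\cA$, let $\cA_r$ be the same $G$--module with the same involution and with product
$$x\cdot y=e^{ir(\chi,\psi)}xy,$$
for $x$, $y$ of $Z_G$--weights $\chi$, $\psi$. This is Rieffel's deformation \cite{Ri}. It is again an ergodic $G$--algebra, as $x\mapsto x\otimes v_\chi$ embeds it, preserving the trace, in the tensor product of $A$ with a twisted group von Neumann algebra of $\widehat{Z_G}$.

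Similarly, let $\Omega_{V,W}$ act as $e^{ir(\chi,\psi)}$ on the tensor product of the weight spaces $V_\chi$ and $W_\psi$. These unitaries are intertwiners, and they make the identity functor into a tensor autoequivalence $\Theta_r$ of $\Rep(G)$ with inverse $\Theta_{-r}$.

\sub{2.4. Left actions.}
Let $G$ act on a unital $^*$--algebra $\cQ$, with finite dimensional isotypic components which span $\cQ$. A {\it left action} is a family of equivariant unital $^*$--homomorphisms $\eta_V:\cQ\to\End(V)\otimes\cQ$, natural in $V\in\Rep(G)$, with $\eta_\iota=\id$ and $\eta_{V\otimes W}=(\id\otimes\eta_W)\eta_V$. This is the same as a Yetter--Drinfeld structure. We set
$$\cQ^\natural=\{x:\eta_V(x)=1\otimes x\text{ for all }V\}.$$

\begin{lemma}\label{pi}
Let $\tr$ be a faithful positive invariant trace on $\cQ$ such that
\begin{equation}\label{inv}
(\id\otimes\tr)\eta_V(x)=\tr(x)1_V\quad\text{for all }V,\ x.
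\end{equation}
Then $\pi(V_{ab})x=\eta_V(x)_{ab}$ extends to a $^*$--representation of $C(G)$ on $L^2(\cQ)$, covariant for the conjugation action of $G$ on itself. Its spectral subspace at $e$ is the closure of $\cQ^\natural$.
\end{lemma}

\begin{proof}
The axioms say that $\pi$ is a well defined covariant representation of the algebra $\cO(G)$ on $\cQ$. By \eqref{inv},
$$\sum_a\Big\|\sum_b\pi(V_{ab})x_b\Big\|_2^2=\sum_{b,c}\tr\big(\eta_V(x_b^*x_c)_{bc}\big)=\sum_b\|x_b\|_2^2 .$$
So the matrix $(\pi(V_{ab}))$ is isometric. It has the inverse $(\pi(\overline{V_{ba}}))$, hence is unitary, and $\pi$ is a bounded $^*$--representation. It extends to the enveloping $C^*$--algebra $C(G)$. The spectral subspace at $e$ is $G$--invariant, so is generated by its $G$--finite vectors, and these lie in $\cQ$.
\end{proof}

\sub{2.5. The duality theorem.}
A left action on an ergodic $G$--algebra $\cC$ is {\it full} if
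\begin{equation}\label{full}
T\eta_V(x)=\eta_W(x)T,\qquad x\in\cC,\quad T\in(\Hom(V,W)\otimes\cC)^G.
\end{equation}
It then defines a tensor $C^*$--category with the objects of $\Rep(G)$, arrow spaces $(\Hom(V,W)\otimes\cC)^G$, and tensor products
$$1_U\otimes T=1\otimes T,\qquad T\otimes1_U=(\id\otimes\eta_U)(T).$$
Its completion under subobjects is denoted by $\cM(G,\cC)$. It is the category of equivariant finite projective $\cC$--modules, which $\eta$ makes into bimodules. The duality theorem states that every dominant tensor functor on $\Rep(G)$ is equivalent to the inclusion $\Rep(G)\to\cM(G,\cC)$ for a unique such $(\cC,\eta)$. See \cite[Theorems 6.2--6.4 and 9.6]{PR} and \cite[Theorem 2.1]{NY}, where fullness is called braided commutativity. Condition \eqref{inv} holds for $\tau$, by Lemma \ref{app2}.

\sub{2.6. Cohen's theorem.}
An integer valued Fourier--Stieltjes transform on a discrete abelian group is a finite integer combination of characteristic functions of cosets of subgroups. This is proved in \cite{Co} and \cite[Theorem 3.1.3]{Ru} for functions with values in $\{0,1\}$. The general case follows, as the function takes finitely many values and the characteristic functions of its level sets are polynomials in it.

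\section{Main results}

We begin with ergodic actions. The proofs of the first three statements are completed in Sect.\ 7.

\begin{theorem}\label{connected}
Let $G$ be connected and let $\cA$ be a factorial ergodic $G$--algebra. Then $\cA\simeq\Mat_n(\C)\otimes\cA_1$ as $G$--algebras, where $Z_G$ acts trivially on the first factor and $S_G$ acts trivially on the second.
\end{theorem}

Thus $S_G$ acts through an irreducible projective representation on $\C^n$, and $\cA_1$ is a twisted group algebra of a lattice \cite{OPT}.

\begin{theorem}\label{ergodic}
Every ergodic $G$--algebra is isomorphic to
$$\Ind_L^G\Big(\big(\Ind_K^L\Mat_n(\C)\big)_r\Big),$$
where $K\subset L\subset G$ are closed subgroups with $S_L\subset K$, the group $K$ acts through an irreducible projective representation, and $r$ is a twisting form of $L$. One may assume that $(\Ind_K^L\Mat_n(\C))_r$ is factorial.
\end{theorem}

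Conversely, all these algebras are ergodic. The theorem applies in particular to the algebra associated in \cite{PR} with any quasitensor functor on $\Rep(G)$.

\begin{corollary}\label{hyperfinite}
a) $G$ acts ergodically on the hyperfinite $II_1$ factor if and only if it has a nonzero twisting form. For connected $G$ this means that the centre has dimension at least $2$.

b) If $G^0$ is semisimple, every factor with an ergodic action of $G$ is finite dimensional.

c) All ergodic actions of $G$ are of type $I$ if and only if $G$ has rank at most $1$.
\end{corollary}

We next describe the tensor categories. A {\it finite crossed algebra} over a compact Lie group $K$ is a twisted group $C^*$--algebra $\cD=\bigoplus_{f\in F}\C u_f$ of a finite normal subgroup $F$ of $K$, together with an ergodic action of $K$ such that
$$\alpha_k(\C u_f)=\C u_{kfk^{-1}},\qquad\alpha_f=\Ad u_f,\qquad k\in K,\ f\in F.$$
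For finite $K$ these appear in \cite{Da1}. The formula $\eta_V(u_f)=V(f)\otimes u_f$ defines a left action, and it is full because $\alpha_f=\Ad u_f$. We thus have a dominant tensor functor $\nu:\Rep(K)\to\cM(K,\cD)$.

\begin{theorem}\label{tensor}
Let $\mu:\Rep(G)\to\cM$ be a dominant tensor functor. There are closed subgroups $K\subset L\subset G$ with $S_L\subset K$, a twisting form $r$ of $L$, a finite crossed algebra $\cD$ over $K$ and a tensor equivalence $\cM\simeq\cM(K,\cD)$ under which $\mu$ is isomorphic to
$$\Rep(G)\xrightarrow{\Res}\Rep(L)\xrightarrow{\Theta_r}\Rep(L)\xrightarrow{\Res}\Rep(K)\xrightarrow{\ \nu\ }\cM(K,\cD).$$
In particular, there is a full and faithful tensor functor from $\cM$ to the Hilbert bimodule representations of $K$ over a finite dimensional $C^*$--algebra.
\end{theorem}

Any such composition is dominant, so the list is exact. Different data may give equivalent functors, and the same holds for the algebras in Theorem \ref{ergodic}.

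\begin{corollary}\label{fibre}
Every unitary fibre functor on $\Rep(G)$ is of the form in Theorem \ref{tensor} with $L^0$ a torus, $K=F$ finite and $\cD$ a full matrix algebra. In particular, every unitary dual $2$--cocycle of $G$ is cohomologous to one induced from a closed subgroup with abelian identity component.
\end{corollary}

Theorem \ref{tensor} and Corollary \ref{fibre} are proved in Sect.\ 8. The corollary answers the question of Etingof and Gelaki \cite[Question 1.1]{Ge} for unitary cocycles. We make no claim about the others.

The algebra $\cD$ cannot be dispensed with.

\begin{example}\label{semion}
Let $K\subset SU(2)$ be cyclic of order $4$, with faithful character $\chi$, and let $F=\{\pm1\}$. Let $\cD=\C\oplus\C u$ be the group algebra of $F$, with $\alpha_k(u)=\chi(k)^2u$. This is a finite crossed algebra. If $X=\nu(\chi)$, then $u$ defines a unitary $R\in(\iota,X\otimes X)$, and $\eta_\chi(u)=-u$ gives
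$$R\otimes1_X=-1_X\otimes R.$$
A tensor functor into the Hilbert spaces would send $X$ to a line, for which the sign is $+$. Hence there is no such functor on $\cM(K,\cD)$.

The defining representation of $SU(2)$ is mapped to $x\simeq X\oplus X$, a pseudoreal object of dimension $2$. The associated ergodic algebra is $\Ind_K^{SU(2)}\cD=\cO(SO(3))$, which is commutative. An embedding of the full subcategory of tensor powers of $x$ would extend to subobjects. So Theorem 6.7 and Corollaries 6.8 and 6.9 of \cite{PR} do not hold as stated. The gap lies in Theorem 11.6 of that paper, according to which a full left action on a module over an induced algebra is defined fibrewise. Here $\eta_\chi$ exchanges the two points of the spectrum of $\cD$. The obstruction is a $3$--cocycle, of the kind known from subfactors of index $4$ \cite{IK,Po}. We do not use Sections 11 and 12 of \cite{PR}.
\end{example}

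\section{Outer actions have finitely many modules}

Let $\cA$ be an ergodic $G$--algebra. By a {\it module} we mean a right $\cA$--module $X=p(V\otimes\cA)$, where $p$ is a projection in $(\End(V)\otimes\cA)^G$. Module maps are matrices over $\cA$, and the invariant ones are called {\it arrows}. Arrow spaces are finite dimensional, so every module is a direct sum of irreducible ones. If $X$ is a module, so is $W\otimes X$.

\begin{proposition}\label{finite}
Let $G$ be connected and $\cA$ factorial. Assume that no nonzero element of the complexified Lie algebra of $G$ acts as an inner derivation of $\cA$. Then there are only finitely many irreducible modules up to equivalence.
\end{proposition}

\begin{proof}
If an irreducible module contains the representation $V$, it is a summand of $V\otimes\cA$. It therefore suffices to find a finite set of irreducible representations, one of which occurs in each nonzero module $X$.

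With the inner product defined by $\tau$, $X$ is a pre-Hilbert space spanned by finite dimensional isotypic components. Right multiplication is a contractive covariant $^*$--representation of the opposite algebra. The opposite algebra satisfies the same assumptions, so we rename it $\cA$ and write its action on the left.

Fix a basis $Y_1,\dots,Y_d$ of the Lie algebra, orthonormal for an invariant inner product. Let $iP_j$ and $i\partial_j$ be the actions of $Y_j$ on $X$ and on $\cA$. Then $P_j$ is symmetric and $[P_j,a]=\partial_ja$. Let $\mathcal V$ be the finite dimensional real vector space of tuples $\varphi=(\varphi_j)$ of selfadjoint elements of $\cA$ for which $Y_j\mapsto\varphi_j$ is equivariant. For $\varphi\in\mathcal V$ put
$$P'_j=P_j+\varphi_j,\qquad\partial'_j=\partial_j+[\varphi_j,\cdot\,].$$
For a finite dimensional invariant selfadjoint subspace $E\subset\cA$, choose an orthonormal basis $(a_i)$ of selfadjoint elements, and put
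$$q(E,\varphi)_{jk}=\sum_i(\partial'_ja_i)^*\,\partial'_ka_i.$$
This is a positive element of the finite dimensional $C^*$--algebra $(\Mat_d(\C)\otimes\cA)^G$, where $G$ acts on $\C^d$ by the adjoint representation. It increases with $E$.

\smallskip
{\it Step 1. There is an $E$ such that $q(E,\varphi)$ is invertible for all $\varphi$.}
Fix $\varphi$. The kernel projection of $q(E,\varphi)$ is equal to a fixed projection $p$ for all large $E$. Then $\sum_j(\partial'_ja)p_{jk}=0$ for all $a\in\cA$. Replacing $a$ by $ab$ gives $\sum_j(\partial'_ja)bp_{jk}=0$. Hence $q(E,\varphi)(1\otimes b)p=0$, and $(1-p)(1\otimes b)p=0$ for all $b\in\cA$. So $p$ commutes with $1\otimes\cA$, and its entries are scalars. Now $\sum_jp_{jk}Y_j$ acts as an inner derivation, which forces $p=0$.

The sets $\{\varphi:q(E,\varphi)\text{ is not invertible}\}$ are thus real algebraic subsets of $\mathcal V$ which decrease to the empty set. By Hilbert's basis theorem one of them is empty. We fix the corresponding $E$.

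\smallskip
{\it Step 2. There is a $\varphi$ such that}
\begin{equation}\label{harm}
\sum_ia_i\,\partial'_ja_i=0,\qquad j=1,\dots,d.
\end{equation}
Let $\varphi$ minimize the nonnegative quadratic function $\sum_{i,j}\|\partial'_ja_i\|_2^2$ on $\mathcal V$. The elements $\partial'_ja_i$ are skew adjoint, so $h_j=\sum_i[a_i,\partial'_ja_i]$ defines an element of $\mathcal V$. The derivative of the function in the direction $\psi$ is $-2\sum_j\tau(\psi_jh_j)$. Taking $\psi=h$ shows that $h=0$. On the other hand $\sum_ia_i^2$ is invariant, hence scalar, and so
$$\sum_i\big(a_i\partial'_ja_i+(\partial'_ja_i)a_i\big)=0.$$
Adding the two relations gives \eqref{harm}. We fix this $\varphi$, and $\kappa>0$ with $q(E,\varphi)\geq\kappa$.

\smallskip
{\it Step 3. The ground state.}
We denote by $C$ various constants independent of $X$. The operator $H=\sum_jP_j'^2$ commutes with $G$. Let $c(V)^2$ be the value of the Casimir operator $\sum_jP_j^2$ on an irreducible $V$. Since the $\varphi_j$ are bounded, the spectrum of $H^{1/2}$ on the isotypic component of type $V$ lies within $C$ of $c(V)$. Only finitely many $V$ have $c(V)$ below a given bound. Hence $H$ has a lowest eigenvalue $\rho^2$, with $\rho\geq0$, attained at a unit vector $\xi$ of some type $V$, and $|c(V)-\rho|\leq C$.

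The vectors $a_i\xi$ lie in the sum of the isotypic components of types $W\subset E\otimes V$. These satisfy $c(W)\leq c(V)+C$. On this sum we therefore have $0\leq H-\rho^2\leq C(\rho+1)$, and it follows that
\begin{equation}\label{est}
\sum_i\|(H-\rho^2)a_i\xi\|^2\leq C(\rho+1)\sum_i\langle a_i\xi,(H-\rho^2)a_i\xi\rangle.
\end{equation}
Now
$$(H-\rho^2)a_i\xi=[H,a_i]\xi=2\sum_j(\partial'_ja_i)P'_j\xi+\sum_j(\partial_j'^2a_i)\xi.$$
By \eqref{harm}, the first term does not contribute to the sum on the right of \eqref{est}, so this sum is at most $C$. On the other hand,
$$\sum_i\Big\|\sum_j(\partial'_ja_i)P'_j\xi\Big\|^2\geq\kappa\sum_j\|P'_j\xi\|^2=\kappa\rho^2 .$$
Thus \eqref{est} gives $2\sqrt\kappa\,\rho-C\leq C(\rho+1)^{1/2}$. This bounds $\rho$, and hence $c(V)$, independently of $X$.
\end{proof}

\section{An application of the idempotent theorem}

Let $T$ be a torus with character group $\Lambda$ and normalized Haar measure $dt$.

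\begin{lemma}\label{cohen}
Let $D\geq0$ be a trigonometric polynomial on $T$. Let $a:\Lambda\times T\to[0,\infty)$ and $b:\Lambda\times T\to\Z$ be finitely supported in the second variable for each value of the first. Assume that $a(\sigma,t)\in D(t)\Z$ for all $\sigma$, $t$, and that
\begin{equation}\label{ab}
\sum_ta(\sigma,t)\lambda(t)=\sum_sb(\lambda,s)\overline{\sigma(s)},\qquad\lambda,\sigma\in\Lambda.
\end{equation}
Then there is a measure $\omega$ on $T$ with $\int\lambda\,d\omega=b(\lambda,e)$ for all $\lambda$, and its absolutely continuous part is a constant multiple of $D\,dt$.
\end{lemma}

\begin{proof}
Let $\mathfrak m_\sigma$ denote the limit of averages over large cubes in $\Lambda$. By \eqref{ab},
\begin{equation}\label{mean}
b(\lambda,s)=\mathfrak m_\sigma\sum_ta(\sigma,t)\lambda(t)\sigma(s).
\end{equation}
So $b$ is positive definite on $\Lambda\times T$, regarded as a discrete group. By the theorems of Bochner and Cohen, it is a finite combination of characteristic functions of cosets.

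\smallskip
{\it Step 1. The form of $b$.}
The cosets of those subgroups which meet $\{0\}\times T$ in an infinite group may be discarded. Indeed, fix $\lambda$. Their total contribution to $b(\lambda,\cdot)$ is finitely supported, since both $b(\lambda,\cdot)$ and the contribution of the other cosets are. It is therefore the Fourier transform of an absolutely continuous measure on the dual of the discrete group $T$. It is also a combination of cosets of infinite subgroups, so this measure is carried by finitely many closed subgroups of infinite index. Hence it is zero.

Each remaining subgroup projects with finite kernel onto a subgroup of $\Lambda$. The projection splits because $\Lambda$ is free abelian, and homomorphisms into $T$ extend to $\Lambda$ because $T$ is divisible. Hence $b$ is a finite combination of characteristic functions of sets
$$\{(\lambda,s_j\theta_j(\lambda)):\lambda\in\Lambda_j\},$$
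where $\Lambda_j$ is a coset in $\Lambda$, $s_j\in T$ and $\theta_j\in\Hom(\Lambda,T)$.

\smallskip
{\it Step 2. The form of $a$.}
Substitute this in \eqref{ab} and fix $\sigma$. The left hand side, and the terms for which $\Lambda_j$ has finite index, are finite combinations of characters in the variable $\lambda$. The other terms are supported on a set of density zero. A finite combination of characters which vanishes outside such a set has mean square zero, so is zero. We may therefore drop the terms of infinite index.

Expand the characteristic function of each remaining $\Lambda_j$ in characters, and write $\overline{\sigma(\theta_j(\lambda))}=\lambda(\phi_j(\sigma))$ with $\phi_j\in\Hom(\Lambda,T)$. After relabelling we obtain an equality of measures on $T$,
\begin{equation}\label{aform}
\sum_ta(\sigma,t)\delta_t=\sum_{j=1}^kc_j\,\sigma(s_j)\,\delta_{z_j\phi_j(\sigma)},\qquad\sigma\in\Lambda,
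\end{equation}
with $c_j\in\C$ and $s_j,z_j\in T$ independent of $\sigma$.

\smallskip
{\it Step 3. Integrality.}
Let $Y$ be the closure of the image of $\Lambda$ under the homomorphism $\sigma\mapsto(\sigma(s_j),\phi_j(\sigma))_j$ into $(\T\times T)^k$. The right hand side of \eqref{aform} extends to a weakly continuous family of measures $a_y$, $y\in Y$. By \eqref{mean} and equidistribution, $\omega=\int_Ya_y\,dy$ satisfies $\int\lambda\,d\omega=b(\lambda,e)$.

On a connected component $Y'$ of $Y$, collect terms to write
$$a_y=\sum_\psi p_\psi(y)\delta_{\psi(y)},$$
where the $\psi:Y'\to T$ are distinct affine maps and the $p_\psi$ are real analytic. The points $\psi(y)$ are distinct on a dense open set $Y''\subset Y'$. At points of $Y''$ coming from $\Lambda$ we have $p_\psi(y)\in D(\psi(y))\Z$, and such points are dense.

If $D\circ\psi$ vanishes identically, so does $p_\psi$. Otherwise, take a nonempty connected open subset of $Y''$ on which $D\circ\psi$ has no zero. There $p_\psi/D\circ\psi$ is continuous and is an integer on a dense set, so it is constant. In both cases, by analyticity, $p_\psi$ is a constant multiple of $D\circ\psi$ on $Y'$.

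Consequently $\omega$ is $D$ times a linear combination of the measures $\psi_*(dy|_{Y'})$. Each of these is an invariant measure on a coset of a subtorus, so it is either singular or a multiple of $dt$.
\end{proof}

\section{A symmetric trace formula}

\begin{proposition}\label{trace}
Let $G$ be the product of a torus and a connected, simply connected semisimple group $S$. If some factorial ergodic $G$--algebra $\cA$ has only finitely many irreducible modules, then $S$ is trivial.
\end{proposition}

The proof occupies this section.

\sub{6.1. The algebra $\cQ$.}
Let $X_1,\dots,X_m$ represent the irreducible modules. Module maps carry the trace $\Tr\otimes\tau$, which we denote by $\Tr$. Put $d_i=\Tr(1_{X_i})>0$ and $\tau_i=d_i^{-1}\Tr$. Let $\End(X_i)$ be the algebra of all module maps of $X_i$, and set
$$\cQ=\bigoplus_i\End(X_i),\qquad\tr(q)=\sum_id_i\Tr(q_i).$$
The isotypic components of $\cQ$ are finite dimensional.

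The arrow space $(X_j,X)$ is a Hilbert space with inner product $w^*w'$. Sums over arrows will always run over orthonormal bases. For $q\in\cQ$ and any module $X$ put
$$q_X=\sum_j\sum_{w\in(X_j,X)}wq_jw^*.$$
This identifies $\cQ$ with the algebra of all families of module maps $(q_X)$ that commute with the arrows. The matrix entries of $q_{V\otimes X}\in\End(V)\otimes\End(X)$ form such families. We may therefore define $\eta_V(q)\in\End(V)\otimes\cQ$ by $\eta_V(q)_X=q_{V\otimes X}$, and $\eta$ is clearly a left action. It satisfies \eqref{inv}, by Lemma \ref{app1}. If we write arrows into $V\otimes X_i$ as $w=\sum_a\varepsilon_a\otimes w_a$, the representation of Lemma \ref{pi} on $\cH=L^2(\cQ)$ is given by
\begin{equation}\label{piQ}
(\pi(V_{ab})q)_i=\sum_j\ \sum_{w\in(X_j,V\otimes X_i)}w_aq_jw_b^*.
\end{equation}

We claim that $\cQ^\natural=\C$. If $q\in\cQ^\natural$, then $q_{V\otimes\cA}=1\otimes q_\cA$ with $q_\cA\in\cA$. Commutation with the arrows $\cA\to V\otimes\cA$ shows that $q_\cA$ commutes with their entries, which span $\cA$. So $q_\cA$ is a scalar. Every module is a summand of some $V\otimes\cA$, hence $q$ is a scalar.

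\sub{6.2. The symmetry.}
The operator $\pi(\ch_V)$ commutes with $G$, so it acts on the finite dimensional space
$$(W\otimes\cH)^G=\bigoplus_i(X_i,W\otimes X_i).$$
Let $\Phi(V,W)$ be its trace there. Only the terms of \eqref{piQ} with $j=i$ contribute, and
$$\Phi(V,W)=\sum_i\ \sum_{w\in(X_i,V\otimes X_i)}\ \sum_{y\in(X_i,W\otimes X_i)}\ \sum_{a,b}\tau_i(y_b^*w_ay_bw_a^*).$$
Since $\tau_i$ is a trace, the complex conjugate of the summand is $\tau_i(w_a^*y_bw_ay_b^*)$. Extending $\Phi$ biadditively to virtual characters, we conclude that
\begin{equation}\label{sym}
\Phi(f,h)=\overline{\Phi(h,f)}.
\end{equation}

\sub{6.3. The spectral decomposition.}
Class functions act by commuting normal operators on each isotypic component of $\cH$. Hence $\cH=\bigoplus_c\cH_c$, where $\cH_c$ is the spectral subspace of $\pi$ for the conjugacy class $c$. Put $m_W(c)=\dim(W\otimes\cH_c)^G$ and extend this additively to virtual characters $h$. Then $m_h$ is integer valued and finitely supported, and
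$$\Phi(f,h)=\sum_cf(c)\,m_h(c).$$
By subsect.\ 6.1, $\cH_{\{e\}}$ is the trivial representation, so $m_h(\{e\})=\int_Gh$.

Let $T$ be a maximal torus, $\Lambda$ its character group and $\cW$ the Weyl group. The functions
$$M_\lambda(t)=\sum_{w\in\cW}\lambda(wt),\qquad D(t)=\prod_{\text{roots }\varrho}(1-\varrho(t))$$
on $T$ extend to virtual characters of $G$, and $D\geq0$. Choose $t_c\in c\cap T$ for each class $c$, and define $n_h:T\to\Z$ by
$$\sum_tn_h(t)\delta_t=\sum_cm_h(c)\sum_{w\in\cW}\delta_{wt_c}.$$
For virtual characters $f$, $h$ we then have
$$\Phi(fM_\lambda,h)=\sum_tn_h(t)f(t)\lambda(t).$$

Suppose that $D(t_c)\neq0$. Since $S$ is simply connected, the centralizer of $t_c$ is $T$. By Mackey's imprimitivity theorem, $\cH_c$ is induced from a representation of $T$. By Frobenius reciprocity, $m_{M_\sigma}(c)$ is a sum of weight multiplicities in that representation, so it is nonnegative.

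\sub{6.4. Conclusion.}
Set
$$a(\sigma,t)=D(t)\,n_{M_\sigma}(t),\qquad b(\lambda,s)=n_{DM_\lambda}(s).$$
We have just seen that $a\geq0$. Equation \eqref{ab} is the identity $\Phi(DM_\lambda,M_\sigma)=\overline{\Phi(M_\sigma,DM_\lambda)}$, a case of \eqref{sym}. So Lemma \ref{cohen} applies. On the other hand, by Weyl's integration formula,
$$b(\lambda,e)=|\cW|\int_GDM_\lambda=|\cW|\int_TD^2\lambda\,dt.$$
Thus $\omega=|\cW|D^2dt$, and the lemma shows that $D^2$ is a constant multiple of $D$. Since $D$ is continuous and nonzero almost everywhere, it is a nonzero constant. If there were a root we would have $D(e)=0$. Hence $S$ is trivial.\qed

\section{The classification of ergodic actions}

\begin{proof}[Proof of Theorem \ref{connected}]
We replace $G$ by its image in the automorphism group of $\cA$, and then by a finite cover which is the product of a torus and a simply connected group. The Lie algebra $\mathfrak g$ now acts faithfully, by derivations $\delta_Y$.

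The elements of $\mathfrak g_\C$ acting by inner derivations form an ideal stable under complex conjugation. It is the complexification of an ideal $\mathfrak i$ of $\mathfrak g$. For $Y\in\mathfrak i$, let $\varphi(Y)$ be the unique element of trace zero which implements $\delta_Y$. By uniqueness, $\varphi(Y)$ is skew adjoint and $\varphi$ is equivariant. Hence
$$[\varphi(Y),\varphi(Y')]=\delta_Y\varphi(Y')=\varphi([Y,Y']).$$
If $Y\in\mathfrak i$ is central in $\mathfrak g$, then $\varphi(Y)$ is invariant, so $Y=0$. It follows that $G=S_1\times G_2$, where $S_1$ is simply connected and semisimple with Lie algebra $\mathfrak i$.

The homomorphism $\varphi$ integrates to a unitary representation of $S_1$ in $A$ with bounded Casimir operator. It has finitely many irreducible types, so the unital algebra $\mathcal B$ generated by $\varphi(\mathfrak i)$ is finite dimensional. The group $G_2$ fixes $\mathcal B$ pointwise, and $S_1$ acts on $\cA$ through unitaries of $\mathcal B$. The centre of $\mathcal B$ is thus fixed by $G$, and $\mathcal B\simeq\Mat_n(\C)$.

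Now $\cA=\mathcal B\otimes\cA_1$, where $\cA_1=\mathcal B'\cap\cA$ is a factorial ergodic $G_2$--algebra on which $S_1$ acts trivially. An element of the complexified Lie algebra of $G_2$ which is inner on $\cA_1$ is inner on $\cA$, hence zero. By Propositions \ref{finite} and \ref{trace}, $G_2$ is a torus.
\end{proof}

The next lemma will be used again in Sect.\ 8.

\begin{lemma}\label{lift}
Let $\Lambda_1\subset\Lambda_2$ be $G$--invariant subgroups of $\widehat{Z_G}$. Let $\beta:\Lambda_1\times\Lambda_2\to\T$ be an invariant bicharacter with $\beta(\chi,\chi)=1$ for $\chi\in\Lambda_1$. Then there are a twisting form $r$ and an integer $N\geq1$ such that $e^{2ir}=\beta$ on $N\Lambda_1\times\Lambda_2$.
\end{lemma}

\begin{proof}
Choose $\Lambda'$ such that $\Lambda_1\oplus\Lambda'$ has finite index $k$ in $\Lambda_2$. Taking logarithms on pairs of basis vectors, we find an alternating real form $r_0$ on $\Lambda_1\oplus\Lambda'$ with $e^{2ir_0}=\beta$ on $\Lambda_1\times(\Lambda_1\oplus\Lambda')$. Extend it to an alternating form on $\widehat{Z_G}\otimes\R$. As $r_0(k\chi,\psi)=r_0(\chi,k\psi)$, we have $e^{2ir_0}=\beta$ on $k\Lambda_1\times\Lambda_2$. The same holds for each translate of $r_0$ under $G/G^0$. Let $r$ be the average of these translates and $N=k|G/G^0|$.
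\end{proof}

\begin{proof}[Proof of Theorem \ref{ergodic}]
By imprimitivity we may assume that $\cA$ is factorial, and take $L=G$. Write $Z=Z_G$. The algebra $\cA^{G^0}$ is finite dimensional. Its minimal projections cut $\cA$ down to factorial ergodic $G^0$--algebras. By Theorem \ref{connected}, these corners have finite dimensional $Z$--fixed algebras. Hence $\cA^Z$ is finite dimensional.

Let $p$ be a minimal projection of $\cA^Z$. As $Z$ acts ergodically on $p\cA p$, this algebra has a basis of unitaries $v_\chi$ of weight $\chi$, where $\chi$ runs over a subgroup $\Lambda_1$ of $\widehat Z$. They satisfy $v_\chi v_\psi=\beta(\chi,\psi)v_\psi v_\chi$ for an alternating bicharacter $\beta$.

Let $p'$ be another minimal projection. Since $A$ is a factor, $p\cA p'$ contains a nonzero weight vector $v$, and $v^*v\in\C p'$, $vv^*\in\C p$. After normalization, $\Ad v$ is a $Z$--equivariant isomorphism of the two corners. So $(\Lambda_1,\beta)$ does not depend on $p$. It is then $G$--invariant, because $G$ permutes the minimal projections of $\cA^Z$.

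Choose $r$ and $N$ as in Lemma \ref{lift}, with $\Lambda_2=\Lambda_1$. In $p\cA_{-r}p$ the commutation factor is $\beta e^{-2ir}$, so $v_\chi$ is central for $\chi\in N\Lambda_1$. Each corner $p\cA_{-r}p$ is therefore a finitely generated module over its centre, and its weak closure is of type $I$. Hence the weak closure of $\cA_{-r}$ is finite of type $I$. By imprimitivity, $\cA_{-r}\simeq\Ind_K^G\Mat_n(\C)$ for an ergodic action of some $K$. Such an action comes from an irreducible projective representation.

Finally, $\cO(G/K)^Z$ is finite dimensional. So $G^0=ZK^0$, and $S_G\subset K$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{hyperfinite}]
For a factor we have $L=G$ in Theorem \ref{ergodic}. If $G$ has no nonzero twisting form, the factor is finite of type $I$. This proves b) and one half of a).

Conversely, suppose that $G$ has a nonzero twisting form. The invariance conditions are defined over $\mathbb Q$, so there is a nonzero integer valued one, $r$. Let $\Gamma=G/G^0$, of order $m$. The character group $\Lambda$ of the torus $G^0/S_G$ has finite index in $\widehat{Z_G}$. Using an invariant rational complement to the radical of $r$, choose a nonzero invariant subgroup $\Lambda_1\subset m\Lambda$ on which $r$ is nondegenerate.

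The class of the extension $G/S_G$ in $H^2(\Gamma,G^0/S_G)$ is killed by $m$. Hence $G$ maps onto the semidirect product $\widehat{\Lambda_1}\rtimes\Gamma$. This group acts ergodically on the twisted group von Neumann algebra of $\Lambda_1$ with $v_\chi v_\psi=e^{ir(\chi,\psi)}v_{\chi+\psi}$, where $\Gamma$ permutes the $v_\chi$. The bicharacter $e^{2ir}$ is nondegenerate, so this algebra is the hyperfinite $II_1$ factor.

For c), if the rank is at most $1$, no closed subgroup has a nonzero twisting form. Otherwise, induce an irrational rotation algebra from a two-dimensional torus.
\end{proof}

\section{The classification of tensor functors}

Let $\mu:\Rep(G)\to\cM(G,\cC)$ be as in subsect.\ 2.5, and let $\pi$ be the representation of $C(G)$ on $L^2(\cC)$ given by Lemma \ref{pi}. For $w=\sum_a\varepsilon_a\otimes w_a\in(V\otimes\cC)^G$, equation \eqref{full} reads
\begin{equation}\label{bc}
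\sum_b\big(\pi(V_{ab})x\big)\,w_b=w_ax,\qquad x\in\cC.
\end{equation}
The entries of such elements $w$ span $\cC$.

\sub{8.1. Reduction to a subgroup.}

\begin{lemma}\label{reduce}
There is a closed subgroup $L$ such that $\cC^\natural=\cO(G/L)$ and $\cC=\Ind_L^G\cC_1$, where $\cC_1$ has a full left action with $\cC_1^\natural=\C$. Moreover $\cM(G,\cC)\simeq\cM(L,\cC_1)$, and $\mu$ is the restriction to $L$ followed by the inclusion of $\Rep(L)$.
\end{lemma}

\begin{proof}
$\cC^\natural$ is an invariant $^*$--subalgebra, central by \eqref{bc}. Imprimitivity gives $L$ and $\cC_1$. The maps $\eta_V$ are $\cC^\natural$--linear, so they pass to the fibre $\cC_1$.

Evaluation at the base point identifies $(\Hom(V,W)\otimes\cC)^G$ with $(\Hom(V,W)\otimes\cC_1)^L$, and the latter contains $\Hom_L(V,W)$. By \eqref{full}, the maps $\eta_V$ on $\cC_1$ are then natural for $L$--intertwiners. Every representation of $L$ is a summand of a restricted one. Hence they extend to a full left action for $L$, with the same tensor category. By equivariance, $\Ind_L^G\cC_1^\natural\subset\cC^\natural$, so $\cC_1^\natural=\C$.
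\end{proof}

For $g\in G$ let
$$\cC(g)=\{x\in\cC:\eta_V(x)=V(g)\otimes x\text{ for all }V\}.$$
Then $\cC(g)\cC(h)\subset\cC(gh)$, $\cC(g)^*=\cC(g^{-1})$ and $\alpha_k\cC(g)=\cC(kgk^{-1})$. Suppose that $\cC(e)=\cC^\natural$ is $\C$. Each nonzero $\cC(g)$ is then spanned by a unitary $u_g$. Putting $x=u_g$ in \eqref{bc}, and using $(V(g)\otimes1)w=(1\otimes\alpha_g^{-1})w$, gives
\begin{equation}\label{inner}
\alpha_g=\Ad u_g.
\end{equation}
If $\cC$ is also finite dimensional, $\pi$ is diagonalizable, and so $\cC$ is a finite crossed algebra. Our aim is to reduce to this case.

\sub{8.2. The support of $\pi$.}
Let $\Sigma$ be the closed subgroup generated by the support of $\pi$. It is normal in $G$.

\begin{lemma}\label{support}
If $\cC^\natural=\C$, then $\Sigma^0\subset Z_G$.
\end{lemma}

\begin{proof}
We first show that $\Sigma$ acts trivially on the centre of $\cC$. Let $w\in(V\otimes\cC)^G$ have central entries, and let $g$ lie in the support of $\pi$. Fix $a$ and put
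$$y=\sum_bV_{ab}(g)w_b-w_a,\qquad f_b=V_{ab}(g)-V_{ab}\in\cO(G).$$
By \eqref{bc}, $yx=\sum_bw_b\pi(f_b)x$, so that
$$\|yx\|_2^2\leq C\sum_b\|\pi(f_b)x\|_2^2,\qquad x\in\cC.$$
Replace $x$ by $\pi(W_{cd})x$ and sum over $c$, $d$. As $\eta_W$ is a $^*$--homomorphism and $\sum_{c,d}|W_{cd}|^2=\dim W$, we obtain
$$\tau\Big(y^*y\;\pi\Big(\frac{\ch_W}{\dim W}\Big)(xx^*)\Big)\leq C\sum_b\|\pi(f_b)x\|_2^2.$$
Take $W=(\iota\oplus U)^{\otimes n}$ with $U$ faithful. Then $\ch_W/\dim W$ tends boundedly to the characteristic function of $\{e\}$. The spectral subspace at $e$ is $\C1$, so in the limit
$$\|y\|_2^2\,\|x\|_2^2\leq C\sum_b\|\pi(f_b)x\|_2^2.$$
The $f_b$ vanish at $g$, which lies in the support of $\pi$. The right hand side can thus be made arbitrarily small with $\|x\|_2=1$, and $y=0$. This says that $(V(g)\otimes1)w=w$, that is, $\alpha_g$ fixes the entries of $w$. These entries span the centre.

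Now write $\cC$ as in Theorem \ref{ergodic}, with centre $\cO(G/L)$. We have shown that $\Sigma\subset L$, and so $S_\Sigma\subset S_L\subset K$. As a $G$--module, $\cC$ is $\Ind_K^G\Mat_n(\C)$. Since $S_\Sigma$ is normal in $G$, its irreducible subrepresentations in $\cC$ have dimension at most $n^2$. Since it is semisimple, there are only finitely many types. Hence $S_\Sigma$ acts norm continuously on $L^2(\cC)$.

A nontrivial automorphism of a commutative $C^*$--algebra is at distance $2$ from the identity. The connected group $S_\Sigma$ therefore acts trivially on $\pi(C(G))$. By covariance it commutes with the support of $\pi$, hence with $\Sigma$. Being semisimple and abelian, it is trivial. So $\Sigma^0$ is a normal torus of $G$, and lies in $Z_G$.
\end{proof}

\sub{8.3. The weights of $\cC$.}
We keep the assumption $\cC^\natural=\C$ and write $S=S_G$, $Z=Z_G$. The representation $\pi$ factors through $C(\Sigma)$, and $\cO(\Sigma)$, being a quotient of $\cO(G)$, preserves $\cC$. By Lemma \ref{support} the group $\Gamma=\Sigma/(\Sigma\cap Z)$ is finite. The functions on $\Gamma$ thus define a grading $\cC=\bigoplus_{\gamma\in\Gamma}\cC_\gamma$ of the $^*$--algebra $\cC$. Each $\cC_\gamma$ is preserved by the connected group $G^0$.

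On the neutral component $\cC_0$, $\pi$ is supported in $Z$, so it commutes with $G^0$. It is then diagonalizable on each of the finite dimensional isotypic components for $G^0$. Hence
$$\cC_0=\bigoplus_{g\in\Delta}\C u_g,$$
where $\Delta$ is a subgroup of $Z$, normal in $G$. The group $G^0$ acts on $u_g$ by a character, trivial on $S$. Let $\chi_g$ be its restriction to $Z$. The map $g\mapsto\chi_g$ is an equivariant homomorphism. Its kernel is finite, since $\cC^{G^0}$ is finite dimensional. In particular $\Delta$ is finitely generated. By \eqref{inner}, $\chi_g(g)=1$.

\begin{lemma}\label{weights}
$S$ acts trivially on $\cC$, and the weights of $Z$ in $\cC$ lie in finitely many cosets of $\chi(\Delta)$.
\end{lemma}

\begin{proof}
Let $x_1,\dots,x_N$ be an orthonormal basis of an irreducible $S$--subspace of $\cC_\gamma$. The products $x_i^*x_j$ and $x_ix_j^*$ lie in $\cC_0$, so are fixed by $S$. By Schur's orthogonality relations they vanish for $i\neq j$, and $p=x_i^*x_i$ does not depend on $i$. If $N\geq2$, then $p^2=x_1^*(x_1x_2^*)x_2=0$, which is absurd. So $N=1$, and $S$ acts trivially.

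Next let $x_1,\dots,x_N\in\cC_\gamma$ be nonzero vectors with weights in distinct cosets of $\chi(\Delta)$. For $i\neq j$ we have $x_i^*x_j=0$, as its weight does not occur in $\cC_0$. The elements $x_ix_i^*$ are thus mutually orthogonal, nonzero and positive in $\cC_0^Z$. So $N\leq\dim\cC_0^Z<\infty$.
\end{proof}

\sub{8.4. Untwisting.}

\begin{proof}[Proof of Theorem \ref{tensor}]
By Lemma \ref{reduce} we may assume that $\cC^\natural=\C$, and take $L=G$. Choose a multiple $\Delta_1$ of $\Delta$ which is torsion free, so that $\chi$ is injective on it. Apply Lemma \ref{lift} to $\Lambda_1=\chi(\Delta_1)$, $\Lambda_2=\widehat Z$ and $\beta(\chi_g,\psi)=\psi(g)$. We obtain a twisting form $r$ and an invariant subgroup $\Delta_2$ of finite index in $\Delta$ such that
\begin{equation}\label{untwist}
\psi(g)=e^{2ir(\chi_g,\psi)},\qquad g\in\Delta_2,\ \psi\in\widehat Z.
\end{equation}
Let $\mu'=\mu\circ\Theta_r$, and let $\cC'$ be its ergodic algebra. The multiplicity spaces $(\iota,\mu V)$ are unchanged, so $\cC'\simeq\cC$ as $G$--modules.

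We claim that $\chi_g$ is a weight of $\cC'^\natural$ for each $g\in\Delta_2$. Let $\vartheta$ denote the flip in $\Rep(G)$. For a tensor functor $\mu$ with structure unitaries $J_{V,W}:\mu V\otimes\mu W\to\mu(V\otimes W)$, consider the following condition on $w\in(\iota,\mu V)$:
$$J_{V,W}\circ(w\otimes1_{\mu W})=\mu(\vartheta_{W,V})\circ J_{W,V}\circ(1_{\mu W}\otimes w)\quad\text{for all }W.$$
It is invariant under equivalences. In the model of subsect.\ 2.5 it says that the entries of $w$ lie in $\cC^\natural$. For $\mu'$ we have $J=\Omega$, and $\vartheta_{W,V}\Omega_{W,V}=\Omega_{V,W}^{-1}\vartheta_{W,V}$ because $r$ is alternating. Hence $w\in(V\otimes\cC)^G$ has entries in $\cC'^\natural$, when regarded as an arrow for $\mu'$, if and only if
\begin{equation}\label{transp}
(\Omega_{V,W}^2\otimes1)(\id\otimes\eta_W)(w)=\sum_a\varepsilon_a\otimes1_W\otimes w_a\quad\text{for all }W.
\end{equation}
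Let $V$ be the conjugate of the span of the $u_h$, for $h$ in the finite conjugacy class of $g$. Put $w=\sum_h\overline{u_h}\otimes u_h$. Then
$$(\id\otimes\eta_W)(w)=\sum_h\overline{u_h}\otimes W(h)\otimes u_h.$$
On $\overline{u_h}\otimes W_\psi$, the operator $W(h)$ acts by $\psi(h)$ and $\Omega^2_{V,W}$ acts by $e^{-2ir(\chi_h,\psi)}$. So \eqref{transp} follows from \eqref{untwist}. As $G$ permutes the lines $\C\overline{u_h}$ transitively, all the entries of $w$ in $\cC'$ are nonzero. They have weights $\chi_h$, and the claim follows.

Now apply Lemma \ref{reduce} to $\mu'$. We get $\cC'^\natural=\cO(G/K)$ and $\cC'=\Ind_K^G\cD$, with $\cD^\natural=\C$. The normal subgroup $S$ acts trivially on $\cC'$, so $S\subset K$. Thus $K^0=SZ_1$, where $Z_1=(Z\cap K)^0$.

A weight of $\cO(G/K)$ is trivial on one of the finitely many conjugates of $Z_1$. By the claim, the lattice $\chi(\Delta_2)$ is covered by the annihilators of these conjugates. A lattice is not a finite union of subgroups of infinite index. So one of the conjugates is annihilated by a subgroup of finite index in $\chi(\Delta)$, and, being connected, by all of $\chi(\Delta)$. Since $\chi(\Delta)$ is invariant, it annihilates $Z_1$.

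By Lemma \ref{weights}, $K^0$ acts on $\cC'$ through finitely many characters. The same is then true for the quotient $\cD$. The isotypic components of $\cD$ for $K^0$ are finite dimensional, so $\cD$ is finite dimensional. By subsect.\ 8.1 it is a finite crossed algebra. Finally,
$$\mu=\mu'\circ\Theta_{-r}\simeq\nu\circ\Res\circ\,\Theta_{-r},$$
which has the required form.
\end{proof}

\begin{proof}[Proof of Corollary \ref{fibre}]
If $\cM(K,\cD)$ is the category of Hilbert spaces, the multiplicity of an irreducible $V$ in $\cD$ is the dimension of $\nu\overline V$. This is $\dim V$, by the proof of Lemma \ref{app2}. Hence $K$ is finite and $|K|=\dim\cD=|F|$. The centre of $\cD$ is fixed by $F=K$, so it is trivial. As $S_L\subset K$, the group $S_L$ is trivial and $L^0$ is a torus. The fibre functor factors through $\Rep(L)$, which is the statement about cocycles.
\end{proof}

\section{Appendix}

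We verify \eqref{inv} in the two cases in which it has been used.

\begin{lemma}\label{app1}
The trace and left action of subsect.\ 6.1 satisfy \eqref{inv}.
\end{lemma}

\begin{proof}
For $w\in(X_j,V\otimes X_i)$ put $\tilde w=\sum_a\overline{\varepsilon_a}\otimes w_a^*$. This is an antilinear bijection onto $(X_i,\overline V\otimes X_j)$. Taking traces gives $d_i\,\tilde w^*\tilde v=d_j\,v^*w$. So $w\mapsto(d_i/d_j)^{1/2}\tilde w$ takes orthonormal bases to orthonormal bases. The decomposition of $\overline V\otimes X_j$ into irreducibles then reads
$$\sum_i\ \sum_{w\in(X_j,V\otimes X_i)}d_i\,w_b^*w_a=\delta_{ab}\,d_j1_{X_j}.$$
The $i$--th component of $\eta_V(q)_{ab}$ is $\sum_{j,w}w_aq_jw_b^*$. Therefore
$$\tr(\eta_V(q)_{ab})=\sum_{i,j,w}d_i\Tr(w_b^*w_aq_j)=\delta_{ab}\tr(q).\qedhere$$
\end{proof}

\begin{lemma}\label{app2}
A full left action on an ergodic $G$--algebra $\cC$ satisfies \eqref{inv} for the trace $\tau$.
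\end{lemma}

\begin{proof}
Let $R$, $\overline R$ be the usual solution of the conjugate equations for $V$, and let $d$ be the intrinsic dimension in $\cM(G,\cC)$ \cite{LR}. The image of this solution shows that $d(\mu V)\leq\dim V$. On the other hand,
$$d(\mu V)^{2n}\geq\dim(\mu V^{\otimes n},\mu V^{\otimes n})\geq\int_G|\ch_V|^{2n}.$$
Letting $n\to\infty$ gives $d(\mu V)=\dim V$. So $\mu(R)$, $\mu(\overline R)$ is a standard solution, and for $s\in(\mu V,\mu V)$,
$$(\Tr\otimes\tau)(s)=\mu(R)^*(1\otimes s)\mu(R)=\mu(\overline R)^*(s\otimes1)\mu(\overline R).$$

The kernel of $\tau$ is spanned by the entries of the elements $w\in(U\otimes\cC)^G$, with $U$ irreducible and nontrivial. We must show that the element $E\in\Hom_G(V,U\otimes V)$, obtained by applying $\tau$ to $(\id\otimes\eta_V)(w)=w\otimes1_{\mu V}$, is zero. Take $s=\mu(E^*)\circ(w\otimes1_{\mu V})$. The left hand side above is then $\Tr(E^*E)$. The right hand side is $\mu(T)\circ w$, where
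$$T=\overline R^*(E^*\otimes1)(1_U\otimes\overline R)\in\Hom_G(U,\iota)=0.$$
Hence $E=0$.
\end{proof}

\end{document}
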